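\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\M}{\mathbf M}
\newcommand{\qt}{\mathbb T_\theta^d}
\newcommand{\ri}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Endpoint Schatten class commutators and integral currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Mathematics Subject Classification:} Primary 58B34, 49Q15. Secondary 47B10, 47B47, 19K56.}
\thanks{{\em Key words:} Commutators, Schatten spaces, Fredholm modules, rectifiability, quantum tori}

\begin{abstract}
Let $d\geq2$. We consider an arbitrary Fredholm module $(H,F)$, of the parity of $d$, over commuting self-adjoint operators $x_1,\dots,x_N$. If the commutators $[F,x_j]$ belong to $\Lc_{d,\infty}$, we prove that the $d$-dimensional current defined by the Chern character is an integral cycle: it has finite mass, is rectifiable, and has integer multiplicities. Conversely, every compactly supported integral $d$-cycle in $\R^N$ arises in this way, and its mass is comparable to the infimum of $\max_j\|[F,x_j]\|_{d,\infty}^d$ over all modules representing it.

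As applications, we derive the necessity of the Sobolev condition for endpoint commutators from an upper estimate and a nonzero index. We show that Connes' axioms of dimension, regularity and orientability already force rectifiability. On quantum tori, we show that no Fredholm module of nonzero degree improves on the exponent $d$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the geometric meaning of the endpoint condition
\[
 [F,x]\in\Lc_{d,\infty}
\]
in Connes' quantised calculus. Throughout, $d\geq2$ and $F$ is a symmetry, that is, a self-adjoint unitary operator.

The condition is well understood when $F$ is the sign of the Dirac operator on $\R^d$. By Janson and Wolff \cite{JW}, only constant functions have commutators in $\Lc_d$. The commutator with $f$ lies in $\Lc_{d,\infty}$ precisely when $\nabla f\in L_d$ \cite{RS,CST,LMSZ}, and its singular values then obey a Weyl law \cite{FSZ23}. Connes, Sullivan and Teleman \cite{CST} used this ideal to construct a calculus on quasiconformal manifolds. The corresponding results on quantum tori are due to McDonald, Sukochev and Xiong \cite{MSX} and to Sukochev, Xiong and Zanin \cite{SXZ}. For commutators with Riesz potentials, see Frank, Sukochev and Zanin \cite{FSZ24} in the Euclidean case and Zhang \cite{Zhang} on quantum tori.

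All these theorems begin with a geometry, build an operator from it, and identify a Sobolev space. We go in the opposite direction. We assume nothing about $F$ except the endpoint condition, and we determine exactly which geometric objects this condition produces. They are the integral cycles of Federer and Fleming \cite{FF}.

\subsection*{Main results}

A \emph{module over $\R^N$} consists of a separable Hilbert space $H$, a symmetry $F$, and commuting bounded self-adjoint operators $x=(x_1,\dots,x_N)$ with $[F,x_j]\in\Lc_{d+1}$. If $d$ is even, we also require a grading $\gamma$ which commutes with $x$ and anticommutes with $F$. If $d$ is odd, we put $\gamma=1$. We write $f$ for $f(x)$ and set
\[
 \Theta(f_0,\dots,f_d)=c_d\sum_{\sigma\in S_{d+1}}\sgn(\sigma)
 \Tr\big(\gamma F[F,f_{\sigma(0)}]\cdots[F,f_{\sigma(d)}]\big).
\]
Here $c_d=(2\ri)^{\lceil d/2\rceil}2^{-d-2}v_{d+1}$, and $v_{d+1}$ is the volume of the unit ball of $\R^{d+1}$. This is the antisymmetric part of the Chern character. By \cite{C85}, the formula
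\begin{equation}\label{eq:T}
 T_F(f_0\,df_1\wedge\dots\wedge df_d)=\Theta(f_0,\dots,f_d),\qquad f_j\in C^\infty(\R^N),
\end{equation}
defines a $d$-current without boundary, which we call the \emph{character current}. For the Dirac operator of a closed spin submanifold it is, up to sign, integration over that submanifold. A priori, its coefficients are only distributions. For $K\in\Lc_{d,\infty}$ put
\[
 \Delta(K)=\limsup_{t\to\infty}t^{1/d}\mu(t,K).
\]

Our first theorem bounds the mass of the character current.

\begin{thm}\label{mta}
Let $(H,F,x)$ be a module with $[F,x_j]\in\Lc_{d,\infty}$ for all $j$. For real $f_0,\dots,f_d\in C^\infty(\R^N)$,
\[
 |T_F(f_0\,df_1\wedge\dots\wedge df_d)|\leq C_d\|f_0(x)\|_\infty\prod_{j=1}^d\Delta([F,f_j]).
\]
In particular, $\M(T_F)\leq C_{d,N}\max_j\Delta([F,x_j])^d$.
\end{thm}

The second theorem describes its structure.

\begin{thm}\label{mtb}
Under the same assumption, $T_F$ is an integral cycle. Thus there are a countably $d$-rectifiable set $S$, a measurable orientation $\vec S$ of $S$, and an integer-valued $m\in L_1(S,\mathcal H^d)$ such that
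\[
 T_F(\omega)=\int_S\langle\omega,\vec S\rangle\,m\,d\mathcal H^d .
\]
\end{thm}

The third theorem shows that there is no further restriction.

\begin{thm}\label{mtc}
For every compactly supported integral $d$-cycle $T$ in $\R^N$ there is a module $(H,F,x)$ such that
\[
 T_F=T,\qquad \max_j\|[F,x_j]\|_{d,\infty}^d\leq C_{d,N}\M(T).
\]
\end{thm}

Consequently, a compactly supported $d$-current $T$ is an integral cycle if and only if it is the character current of a module with commutators in $\Lc_{d,\infty}$. In that case
\[
 \M(T)\approx_{d,N}\inf\Big\{\max_j\|[F,x_j]\|_{d,\infty}^d:\ T_F=T\Big\}.
\]

\subsection*{Discussion on the range}

\begin{enumerate}[(i)]
\item The exponent cannot be increased. Take the direct sum of the Dirac modules of concentric spheres of radii $j^{-1/d}$ in $\R^{d+1}$. Its commutators lie in $\Lc_p$ for every $p>d$, but its character current has infinite mass.
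\item If the commutators lie in $(\Lc_{d,\infty})_0$, then $T_F=0$ by Theorem~\ref{mta}. If they lie in $\Lc_{d,\infty}$ and the joint spectrum of $x$ is purely $d$-unrectifiable, then $T_F=0$ by Theorem~\ref{mtb}.
\item The restriction $d\geq2$ is needed. The direct sum of the Hilbert transforms on concentric circles of radii $1/j$ has commutators in $\Lc_{1,\infty}$, while the total length is infinite.
\item In Theorem~\ref{mtc} the joint spectrum of $x$ may be larger than the support of $T$.
\end{enumerate}

\subsection*{Manifolds, spectral triples and quantum tori}

In the three applications, Fredholm modules and spectral triples are unital and have the parity of $d$. The first says that the necessity of the Sobolev condition has a topological cause. It requires no information about the kernel or the symbol of $F$.

\begin{thm}\label{appa}
Let $X$ be a closed connected oriented Riemannian manifold of dimension $d$. Let $(H,F)$ be a Fredholm module over $C(X)$ such that $\Delta([F,f])\leq\kappa\|\nabla f\|_d$ for all $f\in C^\infty(X)$. Then its character current is $k[X]$ for an integer $k$. If $k\neq0$, every real $g\in C(X)$ with $[F,g]\in\Lc_{d,\infty}$ belongs to $W^1_d(X)$, and
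\[
 |k|\,\|\nabla g\|_d\leq C_X\,\kappa^{d-1}\Delta([F,g]).
\]
\end{thm}

Connes \cite{C13} reconstructs a smooth manifold from a commutative spectral triple satisfying five axioms. Without the first order condition and the axiom of finiteness and absolute continuity, one still obtains a rectifiable space.

\begin{thm}\label{appb}
Let $(\mathcal A,H,D)$ be a regular commutative spectral triple with $D$ invertible and $D^{-1}\in\Lc_{d,\infty}$. Suppose that, for finitely many $a_j^\alpha\in\mathcal A$, the operator
\[
 \gamma-\sum_\alpha\sum_{\sigma\in S_d}\sgn(\sigma)\,a_0^\alpha[D,a^\alpha_{\sigma(1)}]\cdots[D,a^\alpha_{\sigma(d)}]
\]
is compact. Let $x$ be a finite self-adjoint tuple in $\mathcal A$ containing the real and imaginary parts of all $a_j^\alpha$. Then there are a countably $d$-rectifiable set $S\subset\R^N$ and $h\in L_1(S,\mathcal H^d)$ such that, for every Dixmier trace $\varphi$,
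\[
 \varphi\big(g(x)|D|^{-d}\big)=\int_Sg\,h\,d\mathcal H^d,\qquad g\in C(\R^N).
\]
\end{thm}

Finally, let $U_1,\dots,U_d$ be the unitary generators of the quantum torus $C(\qt)$. For a Fredholm module over $C(\qt)$ with $[F,U_j]\in\Lc_{d+1}$, put
\[
 \deg F=\frac{(d+1)c_d}{(2\pi\ri)^d}\sum_{\sigma\in S_d}\sgn(\sigma)
 \Tr\big(\gamma F[F,(U_{\sigma(1)}\cdots U_{\sigma(d)})^*][F,U_{\sigma(1)}]\cdots[F,U_{\sigma(d)}]\big).
\]
For $\theta=0$ this is the integer $k$ above. The sign of the Dirac operator has degree $\pm1$ for every $\theta$. The next result shows that the exponent $d$ found in \cite{MSX,SXZ} cannot be improved by changing $F$.

\begin{thm}\label{appc}
If $[F,U_j]\in\Lc_{d,\infty}$ for all $j$, then $|\deg F|\leq C_d\prod_{j=1}^d\Delta([F,U_j])$.
\end{thm}

\subsection*{Principal functions and index formulas}

The closest earlier work is the theory of principal functions. Helton and Howe \cite{HH} expressed traces of antisymmetrised products as integrals of differential forms. Carey and Pincus \cite{CP} introduced principal currents and brought geometric measure theory into the study of almost commuting operators. Vanishing theorems below the critical exponent appear in \cite{HH,DV,C85}. For spectral triples, finiteness of the mass follows from Connes' character formula \cite{C94,CRSZ}, which needs a Dirac operator and regularity assumptions. Voiculescu's quasicentral modulus detects absolute continuity \cite{V}, but it is also positive on certain fractals \cite{DaV}. To our knowledge, neither the rectifiability in Theorem~\ref{mtb} nor the converse in Theorem~\ref{mtc} was known.

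Two ideas in the proofs are borrowed. Averaging a Fredholm index over the position of a singularity comes from \cite{C85} and from work on the quantum Hall effect \cite{BES,PLB}. Decomposing a cycle into boundaries at all dyadic scales is a standard use of the deformation theorem; see \cite{Young}. The two new steps are an endpoint estimate for localised commutators, and a procedure that cancels opposite faces of cubes at the level of operators.

\subsection*{Organisation}

Section~2 collects the facts we quote. Section~3 proves the localisation estimate. Theorems~\ref{mta}, \ref{mtb} and~\ref{mtc} are proved in Sections~4, 5 and~6, respectively. Section~7 treats the applications.

\section{Preliminaries}

\subsection{Operators and ideals}

We write $\mu(t,K)$ for the singular value function of $K$, and $\|K\|_{p,\infty}=\sup_{t>0}t^{1/p}\mu(t,K)$. The ideal $(\Lc_{d,\infty})_0$ consists of those $K$ with $\Delta(K)=0$. For $p>1$ the ideal $\Lc_{p,\infty}$ is normable. We use
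\begin{equation}\label{eq:fan}
 \mu(2t,K+L)\leq\mu(t,K)+\mu(t,L).
\end{equation}
If $B$ is bounded, self-adjoint and invertible, the Riesz integral for $\sgn B$ gives
\begin{equation}\label{eq:sign}
 \|[\sgn B,a]\|_{p,\infty}\leq C\|[B,a]\|_{p,\infty},\qquad p>1,
\end{equation}
with $C$ depending on $p$, $\|B\|_\infty$ and $\|B^{-1}\|_\infty$. It also shows that $[\sgn B,a]$ is compact if $[B,a]$ is.

Sections~2.2 and~2.4, Proposition~\ref{prop:loc} and Section~4 use only the trace property, H\"older's inequality, interpolation and \eqref{eq:fan}. They therefore hold in any semifinite von Neumann algebra; see \cite{LSZ}. We need this only for Theorem~\ref{appc}.

\subsection{Double operator integrals}

Let $x$ be a commuting $n$-tuple of bounded self-adjoint operators. If $m(a,b)=\int e^{\ri\xi\cdot a+\ri\eta\cdot b}\,d\nu(\xi,\eta)$ for a finite measure $\nu$, put
\[
 \mathcal T_m(K)=\int e^{\ri\xi\cdot x}Ke^{\ri\eta\cdot x}\,d\nu(\xi,\eta).
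\]
This map has norm at most $\|\nu\|$ on each $\Lc_q$, $1\leq q\leq\infty$. On $\Lc_2$ it is the function $m$ of left and right multiplication by $x$. Hence
\begin{equation}\label{eq:HS}
 \|\mathcal T_m(K)\|_2^2=\iint|m(a,b)|^2\,d\nu_K(a,b),
\end{equation}
where $\nu_K$ is a compactly supported positive measure of mass $\|K\|_2^2$, independent of $m$. Duhamel's formula gives, for bounded $B$ and $\psi\in C_c^\infty(\R^n)$,
\begin{equation}\label{eq:duhamel}
 [B,\psi(x)]=\sum_{j=1}^n\mathcal T_{m_j}([B,x_j]),\qquad
 m_j(a,b)=\int_0^1\partial_j\psi(ta+(1-t)b)\,dt .
\end{equation}
In particular, the conditions $[B,x_j]\in\Lc_p$ and $[B,x_j]\in\Lc_{p,\infty}$, $p>1$, pass to smooth functions of $x$.

\subsection{Currents}

We follow \cite{Fed}. All currents have compact support, and $\M$ denotes mass. A \emph{cubical chain of size $\ell$} is a finite integer combination of oriented cells of the grid $\ell\mathbb Z^N$. We use two classical theorems.

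\emph{Rectifiable slices} \cite{White1,Jer}. Let $T$ be a real $d$-current of finite mass with $\partial T=0$. Suppose that for every coordinate projection $\pi:\R^N\to\R^d$, almost every slice $\langle T,\pi,y\rangle$ is a finite integer combination of point masses. Then $T$ is an integral cycle.

\emph{Deformation} \cite{FF,White2,Young}. Let $S$ be an integral current whose boundary is a cubical chain of size $\ell$, possibly zero. Then $S=P+\partial Z$, where $P$ is a cubical chain of size $\ell$, $Z$ is an integral current, and
\[
 \M(P)\leq C_N\M(S),\qquad \M(Z)\leq C_N\ell\,\M(S).
\]
Both $P$ and $Z$ are supported within distance $C_N\ell$ of the support of $S$.

\subsection{The character current}

The functional $\Tr(\gamma F[F,f_0]\cdots[F,f_d])$ is a continuous cyclic cocycle on smooth functions, and the antisymmetrisation of a continuous Hochschild cocycle is a current \cite[Part~I and Part~II, Lemma~45]{C85}. This justifies \eqref{eq:T}. By cyclicity, the sum defining $\Theta$ equals $d+1$ times the sum over the permutations fixing $0$.

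The current $T_F$ is supported in the joint spectrum of $x$, and $\partial T_F=0$ because $[F,1]=0$. If $f:\R^N\to\R^n$ is smooth, the module $(H,F,f(x))$ has character current $f_\#T_F$. Character currents add under direct sums. The \emph{opposite} module is obtained by replacing $F$ with $-F$ and, for even $d$, $\gamma$ with $-\gamma$. Its character current is $-T_F$.

\section{A localisation estimate for commutators}

In this section $x$ is a commuting $n$-tuple of bounded self-adjoint operators.

\begin{lem}\label{lem:avg}
Let $\psi\in C_c^\infty(\R^n)$, $m(a,b)=\int_0^1\psi(ta+(1-t)b)\,dt$ and $m^y(a,b)=m(a-y,b-y)$. There is $q=q(n)\in(1,2)$ such that
\[
 \int_{\R^n}\|\mathcal T_{m^y}(K)\|_s^s\,dy\leq C_{\psi,s}\|K\|_s^s,\qquad q\leq s<\infty .
\]
The constant does not depend on $x$.
\end{lem}

\begin{proof}
Consider $K\mapsto(\mathcal T_{m^y}(K))_y$ as a map from $\Lc_s$ to $L_s(\R^n;\Lc_s)$. For $s=\infty$ its norm is at most $C\|\widehat\psi\|_1$. By interpolation it suffices to treat one exponent $q\in(1,2)$.

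Take a smooth dyadic partition of unity $(\eta_k)_{k\geq0}$ on $\R^n$, and put $m_k(a,b)=m(a,b)\eta_k(a-b)$. We have $|m^y(a,b)|\leq C(1+|a-b|)^{-1}$. Moreover $m^y(a,b)=0$ unless $y$ lies within a fixed distance of the segment $[a,b]$. Thus $\int|m_k^y(a,b)|^2dy\leq C2^{-k}$, and \eqref{eq:HS} gives
\[
 \int\|\mathcal T_{m_k^y}(K)\|_2^2\,dy\leq C2^{-k}\|K\|_2^2 .
\]

The function $m_k$ is supported where $|a|,|b|\leq C2^k$, and its derivatives of each order are bounded uniformly in $k$. Hence $\|\widehat{m_k}\|_1\leq C\|m_k\|_{W_2^{n+1}(\R^{2n})}\leq C2^{kn}$. Let $e_y$ be the spectral projection of $x$ for the ball of radius $C2^k$ about $y$. Then $\mathcal T_{m_k^y}(K)=\mathcal T_{m_k^y}(e_yKe_y)$. Factor $K=K_1K_2$ with $\|K_1\|_2^2=\|K_2\|_2^2=\|K\|_1$. Since $\int e_y\,dy=C2^{kn}$, the Cauchy--Schwarz inequality gives
\[
 \int\|\mathcal T_{m_k^y}(K)\|_1\,dy\leq C2^{kn}\int\|e_yK_1\|_2\|K_2e_y\|_2\,dy\leq C2^{2kn}\|K\|_1 .
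\]
Put $\vartheta=\frac1{8n}$ and $\frac1q=\vartheta+\frac{1-\vartheta}2$. By interpolation, the $k$th map has norm at most $C2^{k(2n\vartheta-(1-\vartheta)/2)}$ for the exponent $q$. These norms are summable.
\end{proof}

\begin{prop}\label{prop:loc}
Let $2\leq p<d+1$ and $\psi\in C_c^\infty(\R^n)$. Let $B$ be bounded, with $[B,x_j]\in\Lc_{p,\infty}$ for all $j$. Then
\[
 I(\delta)=\delta^{p-n}\int_{\R^n}\Big\|\Big[B,\psi\Big(\frac{x-y}\delta\Big)\Big]\Big\|_{d+1}^{d+1}dy
\]
is bounded for $\delta>0$. If $p=d$ and $\|B\|_\infty\leq1$, then
\[
 \limsup_{\delta\to0}I(\delta)\leq C_{\psi,d}\max_j\Delta([B,x_j])^d .
\]
\end{prop}

\begin{proof}
Let $q$ be as in Lemma~\ref{lem:avg}, and put $\Phi(t)=\min\{t^q,t^{d+1}\}$. Split $\delta^{-1}[B,x_j]=K_j'+K_j''$, where $K_j'$ contains the singular values greater than $1$. Then
\[
 \|K_j'\|_q^q+\|K_j''\|_{d+1}^{d+1}=J_j(\delta):=\int_0^\infty\Phi\big(\delta^{-1}\mu(t,[B,x_j])\big)\,dt .
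\]
Apply \eqref{eq:duhamel} to the tuple $x/\delta$. It splits $A_y=[B,\psi((x-y)/\delta)]$ as $A_y'+A_y''$, and Lemma~\ref{lem:avg} yields
\[
 \delta^{-n}\int\big(\|A_y'\|_q^q+\|A_y''\|_{d+1}^{d+1}\big)dy\leq C\sum_jJ_j(\delta).
\]
We also have $\|A_y\|_\infty\leq2\|B\|_\infty\|\psi\|_\infty$. Using this bound, \eqref{eq:fan} and $\Phi(s+t)\leq C(s^q+t^{d+1})$, we obtain
\[
 \|A_y\|_{d+1}^{d+1}\leq C\int_0^\infty\Phi(\mu(t,A_y))\,dt\leq C\big(\|A_y'\|_q^q+\|A_y''\|_{d+1}^{d+1}\big).
\]
Therefore $I(\delta)\leq C\delta^p\sum_jJ_j(\delta)$. Since $q<p<d+1$,
\[
 \int_0^\infty\Phi(\delta^{-1}at^{-1/p})\,dt=C(a/\delta)^p,\qquad a>0 .
\]
This proves the first assertion. For the second, take $a>\Delta([B,x_j])$. Then $\mu(t,[B,x_j])\leq at^{-1/d}$ for $t\geq t_0$, and the interval $(0,t_0)$ contributes $O(\delta^{-q})=o(\delta^{-d})$ to $J_j(\delta)$.
\end{proof}

Now let $n=d+1$. Fix a smooth map $\chi:\R^{d+1}\to\R^{d+1}$ with $\chi(z)=z/|z|$ for $|z|\geq1$. If $y$ is not one of the countably many joint eigenvalues of $x$, put
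\[
 g^y=\frac{x-y}{|x-y|},\qquad g^{y,k}=\chi(2^k(x-y)).
\]
Commutators with these tuples are taken componentwise.

\begin{lem}\label{lem:sing}
Let $2\leq p<d+1$, and let $B$ be bounded with $[B,x_j]\in\Lc_{p,\infty}$ for all $j$. Then $[B,g^{y,k}]\to[B,g^y]$ in $\Lc_{d+1}$ for almost every $y$, and also in $L_{d+1,\mathrm{loc}}(dy;\Lc_{d+1})$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:loc} to the components of $\chi(2\,\cdot)-\chi$, with $\delta=2^{-k}$. It gives
\[
 \int\|[B,g^{y,k+1}-g^{y,k}]\|_{d+1}^{d+1}dy\leq C2^{-k(d+1-p)} .
\]
By \eqref{eq:duhamel}, $\|[B,g^{y,0}]\|_{d+1}$ is locally bounded in $y$. Hence the commutators converge in both senses. The limit is $[B,g^y]$, since $g^{y,k}\to g^y$ strongly.
\end{proof}

\section{Proof of Theorem \ref{mta}}

Choose $\lambda_j>\Delta([F,f_j])$ for $0\leq j\leq d$, and put $z_j=f_j(x)/\lambda_j$. Let $T$ be the character current of the module $(H,F,z)$ over $\R^{d+1}$. Define a distribution $\nu$ by
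\[
 \nu(\phi)=T(\phi\,dz_1\wedge\dots\wedge dz_d).
\]
We show that $\nu$ is a measure of total variation at most $C_d$.

Fix $\psi_0\in C_c^\infty(\R^{d+1})$ with integral $1$. For $1\leq j\leq d$ choose $\psi_j\in C_c^\infty(\R^{d+1})$ equal to the $j$th coordinate near the support of $\psi_0$. Write $\psi_j^{y,\delta}(z)=\psi_j((z-y)/\delta)$. Then
\[
 \nu(\psi_0^{y,\delta})=\delta^d\,\Theta(\psi_0^{y,\delta},\dots,\psi_d^{y,\delta}).
\]
The functions $\nu_\delta(y)=\delta^{-d-1}\nu(\psi_0^{y,\delta})$ converge to $\nu$ as distributions. By H\"older's inequality,
\[
 \|\nu_\delta\|_1\leq C_d\,\delta^{-1}\sum_{j=0}^d\int\|[F,\psi_j^{y,\delta}]\|_{d+1}^{d+1}\,dy .
\]
Proposition~\ref{prop:loc}, with $n=d+1$ and $p=d$, gives $\limsup_{\delta\to0}\|\nu_\delta\|_1\leq C_d$. This proves the claim.

Since $\nu$ is supported in the joint spectrum of $z$, we have $|\nu(z_0)|\leq C_d\|f_0(x)\|_\infty/\lambda_0$. Multiplying by $\lambda_0\cdots\lambda_d$, we get
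\[
 |T_F(f_0\,df_1\wedge\dots\wedge df_d)|\leq C_d\|f_0(x)\|_\infty\lambda_1\cdots\lambda_d .
\]
Let $\lambda_j$ decrease to $\Delta([F,f_j])$. The mass estimate follows by taking coordinate functions for $f_1,\dots,f_d$. \qed

\section{An index formula and proof of Theorem \ref{mtb}}

\subsection{The index pairing}

Let $\sigma_0,\dots,\sigma_d$ be anticommuting symmetries on $\mathbb C^{2^{\lceil d/2\rceil}}$. Put $\Gamma_0=1$ for even $d$. For odd $d$, let $\Gamma_0$ be a symmetry proportional to $\sigma_0\cdots\sigma_d$. The trace of $\Gamma_0\sigma_{j_0}\cdots\sigma_{j_d}$ vanishes if two indices coincide. Otherwise it is $\pm(2\ri)^{\lceil d/2\rceil}$ times the sign of the permutation. In this subsection, signs $\pm$ depend only on $d$ and the choice of matrices.

Let $g=(g_0,\dots,g_d)$ be real Borel functions of $x$ with $\sum g_j^2=1$ and all $[F,g_j]$ compact. Put $G=\sum\sigma_j\otimes g_j$ and $\Gamma=\Gamma_0\otimes\gamma$, and write $F$ for $1\otimes F$. Set $(E,O)=(G,F)$ for even $d$, and $(E,O)=(F,G)$ for odd $d$. Then $E$ and $O$ are symmetries, $E$ commutes with $\Gamma$, and $O$ anticommutes with $\Gamma$. Put $P=(1+E)/2$, and let $H^\pm$ be the eigenspaces of $\Gamma$. The usual index pairing is
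\[
 \iota(F,g)=\operatorname{Index}(PO:PH^+\to PH^-).
\]

\begin{lem}\label{lem:index}
If $[F,g_j]\in\Lc_{d+1}$ for all $j$, then $\Theta(g_0,\dots,g_d)=v_{d+1}\ind(F,g)$, where $\ind(F,g)=\pm\iota(F,g)$.
\end{lem}

\begin{proof}
Put $P'=OPO$. By \cite{ASS}, if $k$ is odd and $P-P'\in\Lc_k$, then the trace of $(P-P')^k$ on $H^+$ equals $\iota(F,g)$. Conjugation by $O$ shows that its trace on $H^-$ is $-\iota(F,g)$. Hence $\Tr(\Gamma(P-P')^k)=2\iota(F,g)$.

We have $[O,E]=2O(P-P')$, and $O$ anticommutes with $P-P'$. For even $d$ this gives $F[F,G]^{d+1}=\pm2^{d+1}(P-P')^{d+1}$. For odd $d$ it gives $F[F,G]^{d+1}=\pm2^{d+1}E(P-P')^{d+1}$, and conjugation by $O$ yields
\[
 \Tr\big(\Gamma E(P-P')^{d+1}\big)=\tfrac12\Tr\big(\Gamma(E-OEO)(P-P')^{d+1}\big)=\Tr\big(\Gamma(P-P')^{d+2}\big).
\]
In both cases $\Tr(\Gamma F[F,G]^{d+1})=\pm2^{d+2}\iota(F,g)$. Taking the matrix trace first shows that the left side is $\pm(2\ri)^{\lceil d/2\rceil}c_d^{-1}\Theta(g_0,\dots,g_d)$.
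\end{proof}

\begin{prop}\label{prop:w}
Let $(H,F,x)$ be a module over $\R^{d+1}$ with $[F,x_j]\in\Lc_{p,\infty}$ for some $2\leq p<d+1$. Then $w(y)=\ind(F,g^y)$ is defined almost everywhere, is integrable with compact support, and
\[
 T_F(\omega)=\int_{\R^{d+1}}w\,d\omega .
\]
\end{prop}

\begin{proof}
Since $T_F$ has compact support and no boundary, there is a compactly supported distribution $u$ with $T_F(\omega)=\langle u,d\omega\rangle$. The Jacobian $J=\det D\chi$ is supported in the unit ball, and its integral is $v_{d+1}$ by Stokes' theorem. Thus
\[
 \Theta(g^{y,k})=\big\langle u,2^{k(d+1)}J(2^k(\cdot-y))\big\rangle\longrightarrow v_{d+1}u
\]
as distributions in $y$. By Lemma~\ref{lem:sing} and H\"older's inequality, the left side converges in $L_{1,\mathrm{loc}}$ to $\Theta(g^y)$. This equals $v_{d+1}w(y)$ by Lemma~\ref{lem:index}. Hence $u=w$.
\end{proof}

\subsection{Proof of Theorem \ref{mtb}}

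By Theorem~\ref{mta}, $T_F$ has finite mass. It is real, by Proposition~\ref{prop:w} applied to real $(d+1)$-tuples of smooth functions of $x$. Fix a coordinate projection $\pi$. The slices $\nu_y=\langle T_F,\pi,y\rangle$ are finite signed measures, and
\[
 \int\nu_y(f)\phi(y)\,dy=T_F\big(f\cdot(\phi\circ\pi)\,d\pi_1\wedge\dots\wedge d\pi_d\big).
\]
Let $f$ be real and smooth. Apply Proposition~\ref{prop:w} to the tuple $(f(x),\pi(x))$. We obtain an integer-valued function $w$ such that
\[
 \int\nu_y(h\circ f)\phi(y)\,dy=\iint w(t,y)h'(t)\phi(y)\,dt\,dy
\]
for all test functions $h$ and $\phi$. Hence, for almost every $y$, we have $\nu_y(\{f>t\})=w(t,y)$ for almost every $t$. By right continuity in $t$, the number $\nu_y(\{f>0\})$ is an integer.

Every finite union of open rational boxes has the form $\{f>0\}$ for a smooth $f$. There are countably many such unions, so almost every $\nu_y$ takes integer values on all of them. By regularity it takes integer values on all Borel sets. It is therefore a finite integer combination of point masses. The rectifiable slices theorem completes the proof. \qed

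\section{Proof of Theorem \ref{mtc}}

We write $T$ as a sum of boundaries of cubes and take the direct sum of their modules. This direct sum satisfies the required estimate only up to a logarithm. We remove the logarithm by cancelling oppositely oriented faces away from their edges. We may assume that $N\geq d+1$ and $M=\M(T)>0$. Constants depend only on $d$ and $N$.

\subsection{Decomposition into cubes}\label{sec:cubes}

For $k\in\mathbb Z$, the deformation theorem gives $T=P_k+\partial Z_k$, where $P_k$ is a cubical cycle of size $2^{-k}$, $\M(P_k)\leq CM$ and $\M(Z_k)\leq C2^{-k}M$. Fix $k_0$ so negative that $P_{k_0}=0$. For $k>k_0$, the boundary of $Z_{k-1}-Z_k$ is cubical of size $2^{-k}$. Deforming this current, we find a cubical chain $S_k$ of size $2^{-k}$ with
\[
 \partial S_k=P_k-P_{k-1},\qquad \M(S_k)\leq C2^{-k}M .
\]
Counted with multiplicity, both $P_k$ and $S_k$ consist of at most $C2^{kd}M$ oriented cubes. Let $\mathcal Q$ list the cubes of all $S_k$, with repetitions. They lie in a bounded set, and
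\begin{equation}\label{eq:sum}
 T=\sum_{Q\in\mathcal Q}[\partial Q].
\end{equation}

We next match pieces of these boundaries in stages $k=k_0+1,k_0+2,\dots$. At stage $k$, subdivide the $d$-cubes left over from stage $k-1$, and add all faces of the cubes of $S_k$. Each of the resulting oriented $d$-cubes of side $2^{-k}$ is a subset of a specified $\partial Q$, and their sum is $P_k$. Match coinciding cubes of opposite orientation in pairs until no such pair remains. We call a matched cube a \emph{sheet}. At stage $k$ there are at most $C2^{kd}M$ new sheets. The number of cubes left over is $2^{kd}\M(P_k)\leq C2^{kd}M$.

\subsection{The module of a cube}

Let $V=\mathbb C^{2^{\lfloor d/2\rfloor}}$, with Clifford matrices $\gamma_1,\dots,\gamma_d$ and, for even $d$, grading $\gamma_V$. Let $\mathcal S$ be the Fourier multiplier on $L_2(\R^d;V)$ with symbol $\sum\gamma_j\xi_j/|\xi|$. We identify each $d$-cube of a grid with a cube in $\R^d$ by listing its free coordinates in increasing order.

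For $Q\in\mathcal Q$ put $H_Q=\bigoplus_RL_2(R;V)$, the sum being over the faces of $Q$. Let $\varepsilon_R=\pm1$ be the sign of $R$ in $[\partial Q]$. For even $d$, grade $L_2(R;V)$ by $\varepsilon_R\gamma_V$.

A \emph{cell} is a dyadic subcube $I$ of a face. It has centre $c(I)$ and side $\ell(I)$. Let $W_I$ be the space of $V$-valued functions supported on $I$, constant on its children, and of mean zero. If $I$ is a face, we include the constants as well. Then $H_Q=\bigoplus_IW_I$. Define $x$ and $\Lambda$ to be multiplication by $c(I)$ and $\ell(I)$ on $W_I$.

An operator on $H_Q$ has \emph{range $r$} if its $(I,J)$ block vanishes unless
\[
 r^{-1}\leq\ell(I)/\ell(J)\leq r,\qquad |c(I)-c(J)|\leq r\max\{\ell(I),\ell(J)\}.
\]
Each row and column of such an operator has at most $C_r$ nonzero blocks.

\begin{lem}\label{lem:cube}
There are constants $r,\lambda,\ell_0>0$ and $0<\beta<\alpha\leq1$, depending only on $d$, and self-adjoint operators $A_Q$ on $H_Q$, odd if $d$ is even, with the following properties.
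\begin{enumerate}[{\rm (a)}]
\item $A_Q$ has range $r$, $\|A_Q\|_\infty\leq2$ and $A_Q^2\geq\alpha$.
\item For each face $R$, the compression of $\varepsilon_RA_Q-\lambda\mathcal S$ to the sum of the $W_I$ with $I\subset R$ and $\ell(I)\leq\ell_0\ell(R)$ has norm at most $\beta$.
\item The character current of $(H_Q,\sgn A_Q,x)$ is $[\partial Q]$.
\end{enumerate}
\end{lem}

\begin{proof}
By translation, dilation and passage to the opposite module, it suffices to treat one cube. Identify $\partial Q$ with the round sphere by radial projection, which is smooth on each closed face. On a face, let $\mathsf g$ be the matrix of the round metric. Trivialise the spinor bundle so that the vectors of the orthonormal frame $\mathsf g^{-1/2}\partial$ act as $\varepsilon_R\gamma_j$, and absorb the square root of the volume density. This identifies the $L_2$-spinors with $H_Q$, including the grading.

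Let $F_Q$ be the sign of the Dirac operator. On $R$, the principal symbol of $\varepsilon_RF_Q$ is $\sum\gamma_ju_j$, where $u=\mathsf g^{-1/2}\xi/|\mathsf g^{-1/2}\xi|$. By compactness, $u\cdot\xi/|\xi|\geq\lambda$ for some $\lambda\in(0,1)$. Therefore
\[
 \big|u-\lambda\xi/|\xi|\big|^2\leq1-\lambda^2 .
\]
So the compression of $\varepsilon_RF_Q-\lambda\mathcal S$ to $R$ has essential norm less than $1$. For small $\ell_0$, its compression in (b) has norm at most some $\beta_0<1$.

We claim that $F_Q$ is a norm limit of its truncations to finite range. Let $E_n$ be the projection onto the $W_I$ with $\ell(I)=2^{-n}\ell(Q)$. For $0<s<\frac12$, the $W_2^s$-norm on the sphere is equivalent to $(\sum_n4^{sn}\|E_nv\|_2^2)^{1/2}$; this is the Haar characterisation of Sobolev spaces \cite{Tri}. Since $F_Q$ is self-adjoint and bounded on $W_2^s$,
\[
 \|E_nF_QE_m\|_\infty\leq C2^{-s|n-m|}.
\]
We may therefore restrict to $|n-m|\leq r_0$, with an error tending to zero as $r_0\to\infty$. On each product of faces, the gradient of the kernel of $F_Q$ is $O(|a-b|^{-d-1})$. By the vanishing mean of the Haar functions, the blocks between distant cells with $|n-m|\leq r_0$ have norm at most $C_{r_0}(\ell(I)/|c(I)-c(J)|)^{d+1}$. The Schur test proves the claim.

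Choose $\eta>0$ with $\beta:=\beta_0+\eta<(1-\eta)^2=:\alpha$. Let $A_Q$ be a symmetric truncation of finite range with $\|A_Q-F_Q\|_\infty\leq\eta$. Then (a) and (b) hold.

For (c), note that $[A_Q,x_j]\Lambda^{-1}$ is bounded and $\Lambda\in\Lc_{d,\infty}$ on $H_Q$. So Proposition~\ref{prop:w} applies to $f(x)$ for every smooth $f:\R^N\to\R^{d+1}$. For $y\notin f(\partial Q)$, the function $g=(f-y)/|f-y|$ is continuous on $\partial Q$. Put $G=\sum\sigma_jg_j$. We compare $G(x)$ with the operator $M_G$ of pointwise multiplication.

Let $G_n$ be the step function equal to $G(c(I))$ on each cell of the $n$th generation. Both $G(x)$ and $M_{G_n}$ preserve the finite-dimensional space of step functions of that generation. On its orthogonal complement they differ by $o(1)$ in norm. Hence $G(x)-M_G$ is compact. For even $d$, their positive eigenspaces within this finite-dimensional space have equal dimensions in each degree, since $G$ has trace zero. So $G(x)$ and $M_G$ are then conjugate by an even unitary that differs from $1$ by a compact operator. In either parity they have the same index pairing.

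The path $\sgn((1-t)A_Q+tF_Q)$ consists of symmetries that commute with continuous functions modulo compact operators. Thus $\ind(\sgn A_Q,g(x))$ is the pairing of the Dirac class of the sphere with the pullback by $g$ of the Bott class. By the index theorem, this is the degree of $g$, up to a universal sign. Changing the signs of the $\gamma_j$ and $\gamma_V$ if necessary, we make that sign positive. Proposition~\ref{prop:w} now shows that the character current and $[\partial Q]$ have the same image under every $f$. They are therefore equal.
\end{proof}

\subsection{Cancellation of matched faces}

Put $H=\bigoplus_{Q\in\mathcal Q}H_Q$ and $A=\bigoplus A_Q$, and extend $x$ and $\Lambda$ to $H$ in the same way. By Lemma~\ref{lem:cube}(a),
\begin{equation}\label{eq:weight}
 \|[A,x_j]\Lambda^{-1}\|_\infty\leq C .
\end{equation}
There are at most $C(n-k_0)2^{nd}M$ cells of side $2^{-n}$. Hence $\Lambda$ and $[A,x_j]$ belong to $\Lc_{p,\infty}$ with $p=d+\frac12$.

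Let $h$ be continuous, equal to $0$ on $(-\infty,1]$, equal to $\pi/2$ on $[2,\infty)$, and affine in between. For small $\epsilon>0$ and a cell $I$ contained in a sheet $R$, put
\[
 \phi(I)=h\Big(\epsilon\log\frac{\dist(c(I),\partial R)}{\ell(I)}\Big),
\]
where $\partial R$ is the relative boundary. Put $\phi(I)=0$ for all other cells. We regard $\phi$ as a diagonal operator, and let $\Pi$ be the projection onto the cells with $\phi(I)>0$.

Suppose that $\phi(I)>0$. Then $\dist(c(I),\partial R)>e^{1/\epsilon}\ell(I)$. For small $\epsilon$, this implies $\ell(I)\leq\ell_0\ell(R)$. It also implies that every cell $J$ of the same $\partial Q$ within range $r$ of $I$ lies in the same sheet, and that $|\phi(I)-\phi(J)|\leq C\epsilon$. Consequently,
\begin{equation}\label{eq:slow}
 \|[A,u(t\phi)]\|_\infty\longrightarrow0\quad\text{as }\epsilon\to0,
\end{equation}
for each continuous $u$, uniformly in $t\in[0,1]$ and in $T$. Moreover, $\Pi A\Pi$ is block diagonal with respect to the sheets.

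Two matched sheets carry the same spaces $W_I$ and the same values of $\phi$. Let $U$ exchange the two copies of $W_I$ whenever $\phi(I)>0$, and let $U$ vanish elsewhere. Then $U=U^*$, $U^2=\Pi$, and $U$ commutes with $x$ and $\phi$. For even $d$ it is odd, since matched sheets have opposite gradings. Define
\[
 B_t=\cos^{1/2}(t\phi)\,A\,\cos^{1/2}(t\phi)+\sin(t\phi)\,U,\qquad0\leq t\leq1 .
\]

\begin{lem}\label{lem:cancel}
For a sufficiently small $\epsilon$, depending only on $d$, we have $B_t^2\geq(\alpha-\beta)/2$ for all $t\in[0,1]$. For this $\epsilon$,
\[
 \|[B_1,x_j]\|_{d,\infty}^d\leq CM .
\]
\end{lem}

\begin{proof}
Write $c=\cos(t\phi)$ and $s=\sin(t\phi)$. By \eqref{eq:slow},
\[
 B_t^2=cA^2c+s^2+(cs)^{1/2}\,\Pi(AU+UA)\Pi\,(cs)^{1/2}+o(1)
\]
in norm as $\epsilon\to0$. On a pair of matched sheets, $\Pi A\Pi$ has the form $A_1\oplus(-A_2)$. By Lemma~\ref{lem:cube}(b), both $A_1$ and $A_2$ are within $\beta$ of the same compression of $\lambda\mathcal S$. Hence $\Pi(AU+UA)\Pi$ has norm $\|A_1-A_2\|_\infty\leq2\beta$ on that pair. Since $cs\leq\frac12$, we get $B_t^2\geq\alpha-\beta-o(1)$. Fix $\epsilon$ accordingly.

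For every bounded Borel function $f$,
\begin{equation}\label{eq:comm}
 [B_t,f(x)]=\cos^{1/2}(t\phi)\,[A,f(x)]\,\cos^{1/2}(t\phi).
\end{equation}
By \eqref{eq:weight}, it suffices to estimate the diagonal operator $\Lambda\cos^{1/2}\phi$. We count the cells of side $2^{-n}$ with $\phi(I)<\pi/2$. Such a cell is either left over at stage $n$, or contained in a sheet matched at a stage $k\leq n$. In the second case it lies within distance $e^{2/\epsilon}2^{-n}$ of the boundary of that sheet. Each sheet of stage $k$ therefore contains at most $C2^{(n-k)(d-1)}$ such cells. The total number is at most
\[
 C2^{nd}M+C\sum_{k\leq n}2^{kd}M\,2^{(n-k)(d-1)}\leq C2^{nd}M .
\]
The spaces $W_I$ have bounded dimension. Thus $\|\Lambda\cos^{1/2}\phi\|_{d,\infty}^d\leq CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mtc}]
Put $F_t=\sgn B_t$ and $F=F_1$. Lemma~\ref{lem:cancel} and \eqref{eq:sign} give $\|[F,x_j]\|_{d,\infty}^d\leq CM$. It remains to identify $T_F$.

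Every $F_t$ has commutators with $x$ in $\Lc_{p,\infty}$, where $p=d+\frac12$. Since $F_0=\bigoplus\sgn A_Q$, Lemma~\ref{lem:cube}(c) and \eqref{eq:sum} give $T_{F_0}=T$. Let $f:\R^N\to\R^{d+1}$ be smooth, and form $g^y$ from the tuple $f(x)$. By Lemma~\ref{lem:sing}, $[A,g^y]$ is compact for almost every $y$. For such $y$, \eqref{eq:comm} shows that $[F_t,g^y]$ is compact for every $t$. As $F_t$ is norm continuous, $\ind(F_t,g^y)$ does not depend on $t$. Proposition~\ref{prop:w} gives $f_\#T_{F_1}=f_\#T_{F_0}$. Since $f$ is arbitrary, $T_F=T$.
\end{proof}

\section{Proofs of the applications}

\subsection{Proof of Theorem \ref{appa}}

Embed $X$ in $\R^N$, and let $x$ be the coordinate tuple. By Theorem~\ref{mtb} and the constancy theorem \cite[4.1.31]{Fed}, $T_F=k[X]$ with $k\in\mathbb Z$. Apply Theorem~\ref{mta} to the tuple $(x,g)$. For smooth $f_1,\dots,f_d$, it shows that $\Theta(g-g',f_1,\dots,f_d)\to0$ when smooth functions $g'$ tend uniformly to $g$. Thus
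\[
 \Theta(g,f_1,\dots,f_d)=k\int_Xg\,df_1\wedge\dots\wedge df_d .
\]
Interchange the first two arguments and use Theorem~\ref{mta} again. We obtain
\begin{equation}\label{eq:dual}
 \Big|k\int_Xg\,d(f_1\,df_2\wedge\dots\wedge df_d)\Big|
 \leq C_d\kappa^{d-1}\Delta([F,g])\,\|f_1\|_\infty\prod_{j=2}^d\|\nabla f_j\|_d .
\end{equation}

Consider a form $\omega=b\,du_2\wedge\dots\wedge du_d$, where $b\neq0$ is real, smooth and compactly supported in a chart with coordinates $u$. Choose a smooth $a\geq0$, compactly supported in the chart and positive on the support of $b$, such that $|b|\leq a^{d-1}$ and $\|a\|_d^{d-1}\leq2\|b\|_{d/(d-1)}$. For every $\delta>0$,
\[
 a\,du_j=\cos(u_j/\delta)\,d\big(\delta a\sin(u_j/\delta)\big)-\sin(u_j/\delta)\,d\big(\delta a\cos(u_j/\delta)\big).
\]
Hence $\omega$ is a sum of $2^{d-1}$ forms $f_1\,df_2\wedge\dots\wedge df_d$ with $\|f_1\|_\infty\leq1$ and $\|\nabla f_j\|_d\leq C\|a\|_d+O(\delta)$ for $j\geq2$. Insert this in \eqref{eq:dual} and let $\delta\to0$. A partition of unity then gives
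\[
 \Big|k\int_Xg\,d\omega\Big|\leq C_X\kappa^{d-1}\Delta([F,g])\,\|\omega\|_{d/(d-1)}
\]
for every smooth $(d-1)$-form $\omega$. The theorem follows by duality. \qed

\subsection{Proof of Theorem \ref{appb}}

Put $F=\sgn D$. Then $[F,a]\in\Lc_{d,\infty}$ for $a\in\mathcal A$. Connes' character formula \cite{C94,CRSZ} states that, for every Hochschild cycle $\sum a_0\otimes\dots\otimes a_d$,
\[
 \sum\varphi\big(\gamma a_0[D,a_1]\cdots[D,a_d]|D|^{-d}\big)=c\sum\Tr\big(\gamma F[F,a_0]\cdots[F,a_d]\big),
\]
where $c$ depends only on $d$. Let $g$ be a polynomial. Since $\mathcal A$ is commutative,
\[
 \sum_\alpha\sum_{\sigma\in S_d}\sgn(\sigma)\,g(x)a_0^\alpha\otimes a^\alpha_{\sigma(1)}\otimes\dots\otimes a^\alpha_{\sigma(d)}
\]
is a Hochschild cycle. Dixmier traces vanish on $K|D|^{-d}$ for compact $K$. So the hypothesis gives
\[
 \varphi\big(g(x)|D|^{-d}\big)=\frac c{(d+1)c_d}\,T_F(g\omega),\qquad
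 \omega=\sum_\alpha a_0^\alpha\,da_1^\alpha\wedge\dots\wedge da_d^\alpha .
\]
Here each $a_j^\alpha$ is regarded as a linear function on $\R^N$. By Theorem~\ref{mtb}, the right side has the required form, with $h$ a constant multiple of $\langle\omega,\vec S\rangle m$. Both sides extend continuously to all continuous $g$. \qed

\subsection{Proof of Theorem \ref{appc}}

Let $V_1,\dots,V_d$ be the generators of $C(\mathbb T^d_{-\theta})$. We work in the semifinite algebra $\mathcal B(H)\bar\otimes L_\infty(\mathbb T^d_{-\theta})$ with the product trace. The unitaries $z_j=U_j\otimes V_j$ commute. The operator $[F\otimes1,z_j]=[F,U_j]\otimes V_j$ has the same singular value function as $[F,U_j]$.

Let $T$ be the character current of $F\otimes1$ and the real and imaginary parts of the $z_j$. For each permutation $\sigma$,
\[
 (z_1\cdots z_d)^*=(U_{\sigma(1)}\cdots U_{\sigma(d)})^*\otimes(V_{\sigma(1)}\cdots V_{\sigma(d)})^* .
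\]
So the second tensor factors multiply to $1$ in each term of the character, and
\[
 T\big(\overline{z_1\cdots z_d}\;dz_1\wedge\dots\wedge dz_d\big)=(2\pi\ri)^d\deg F .
\]
Separate real and imaginary parts, and apply the semifinite form of Theorem~\ref{mta}. \qed

\begin{thebibliography}{99}

\bibitem{ASS} J.~Avron, R.~Seiler and B.~Simon. The index of a pair of projections. {\em J. Funct. Anal.}, 120 (1994), 220--237.

\bibitem{BES} J.~Bellissard, A.~van Elst and H.~Schulz-Baldes. The noncommutative geometry of the quantum Hall effect. {\em J. Math. Phys.}, 35 (1994), 5373--5451.

\bibitem{CRSZ} A.~Carey, A.~Rennie, F.~Sukochev and D.~Zanin. Universal measurability and the Hochschild class of the Chern character. {\em J. Spectr. Theory}, 6 (2016), 1--41.

\bibitem{CP} R.~Carey and J.~Pincus. Principal currents. {\em Integral Equations Operator Theory}, 8 (1985), 614--640.

\bibitem{C85} A.~Connes. Non-commutative differential geometry. {\em Publ. Math. IH\'ES}, 62 (1985), 41--144.

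\bibitem{C94} A.~Connes. {\em Noncommutative Geometry}. Academic Press, 1994.

\bibitem{C13} A.~Connes. On the spectral characterization of manifolds. {\em J. Noncommut. Geom.}, 7 (2013), 1--82.

\bibitem{CST} A.~Connes, D.~Sullivan and N.~Teleman. Quasiconformal mappings, operators on Hilbert space, and local formulae for characteristic classes. {\em Topology}, 33 (1994), 663--681.

\bibitem{DaV} G.~David and D.~Voiculescu. $s$-numbers of singular integrals for the invariance of absolutely continuous spectra in fractional dimensions. {\em J. Funct. Anal.}, 94 (1990), 14--26.

\bibitem{DV} R.~Douglas and D.~Voiculescu. On the smoothness of sphere extensions. {\em J. Operator Theory}, 6 (1981), 103--111.

\bibitem{Fed} H.~Federer. {\em Geometric Measure Theory}. Springer, 1969.

\bibitem{FF} H.~Federer and W.~Fleming. Normal and integral currents. {\em Ann. of Math. (2)}, 72 (1960), 458--520.

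\bibitem{FSZ23} R.~Frank, F.~Sukochev and D.~Zanin. Asymptotics of singular values for quantum derivatives. {\em Trans. Amer. Math. Soc.}, 376 (2023), 2047--2088.

\bibitem{FSZ24} R.~Frank, F.~Sukochev and D.~Zanin. Endpoint Schatten class properties of commutators. {\em Adv. Math.}, 450 (2024), 109738.

\bibitem{HH} J.~Helton and R.~Howe. Traces of commutators of integral operators. {\em Acta Math.}, 135 (1975), 271--305.

\bibitem{JW} S.~Janson and T.~Wolff. Schatten classes and commutators of singular integral operators. {\em Ark. Mat.}, 20 (1982), 301--310.

\bibitem{Jer} R.~Jerrard. A new proof of the rectifiable slices theorem. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 1 (2002), 905--924.

\bibitem{LMSZ} S.~Lord, E.~McDonald, F.~Sukochev and D.~Zanin. Quantum differentiability of essentially bounded functions on Euclidean space. {\em J. Funct. Anal.}, 273 (2017), 2353--2387.

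\bibitem{LSZ} S.~Lord, F.~Sukochev and D.~Zanin. {\em Singular Traces: Theory and Applications}. De Gruyter, 2012.

\bibitem{MSX} E.~McDonald, F.~Sukochev and X.~Xiong. Quantum differentiability on quantum tori. {\em Comm. Math. Phys.}, 371 (2019), 1231--1260.

\bibitem{PLB} E.~Prodan, B.~Leung and J.~Bellissard. The non-commutative $n$th-Chern number $(n\geq1)$. {\em J. Phys. A}, 46 (2013), 485202.

\bibitem{RS} R.~Rochberg and S.~Semmes. Nearly weakly orthonormal sequences, singular value estimates, and Calder\'on--Zygmund operators. {\em J. Funct. Anal.}, 86 (1989), 237--306.

\bibitem{SXZ} F.~Sukochev, X.~Xiong and D.~Zanin. Asymptotics of singular values for quantised derivatives on noncommutative tori. {\em J. Funct. Anal.}, 285 (2023), 110021.

\bibitem{Tri} H.~Triebel. {\em Bases in Function Spaces, Sampling, Discrepancy, Numerical Integration}. European Mathematical Society, 2010.

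\bibitem{V} D.~Voiculescu. Some results on norm-ideal perturbations of Hilbert space operators. {\em J. Operator Theory}, 2 (1979), 3--37.

\bibitem{White1} B.~White. Rectifiability of flat chains. {\em Ann. of Math. (2)}, 150 (1999), 165--184.

\bibitem{White2} B.~White. The deformation theorem for flat chains. {\em Acta Math.}, 183 (1999), 255--271.

\bibitem{Young} R.~Young. Quantitative nonorientability of embedded cycles. {\em Duke Math. J.}, 167 (2018), 41--108.

\bibitem{Zhang} X.~Zhang. Endpoint Schatten class properties of commutators on quantum tori. arXiv:2610.16747, 2026.

\end{thebibliography}
\end{document}
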